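\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\card}{\operatorname{card}}
\allowdisplaybreaks

\begin{document}
\title[Irregularities of distribution]{Irregularities of distribution for smooth convex bodies: removing the logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a $C^{\infty}$-dense family of smooth convex bodies, we prove that the least
discrepancy of $N$ points in $\mathbb{T}^{d}$, with respect to all translated and
dilated copies of the body, has exact order $N^{1/2-1/(2d)}$. Thus Beck's factor
$\sqrt{\log N}$ can be removed for the balls of norms arbitrarily close to the
Euclidean one. For Euclidean balls we reduce this factor to $(\log N)^{1/4}$, in
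every dimension.
\end{abstract}
\maketitle

\section{Introduction}

Roth \cite{roth} discovered that, however $N$ points are placed in a square, some
axis-parallel rectangle contains a number of them which differs from the expected
one by a quantity that diverges with $N$. For curved sets the unavoidable error is a
power of $N$. In the case of balls it has been known, up to a logarithm, since the
1980s.

\begin{theorem}[Schmidt, Beck, Montgomery]\label{classical}
Let $d\geq2$. There exist $c_{1},c_{2}>0$ such that for every $N\geq2$
\[
c_{1}N^{1/2-1/(2d)}\leq\inf_{\mathcal{P}_{N}}\sup_{B}
\bigl|\card(\mathcal{P}_{N}\cap B)-N|B|\bigr|
\leq c_{2}N^{1/2-1/(2d)}\sqrt{\log N},
\]
where $\mathcal{P}_{N}$ ranges over the sets of $N$ points in $\mathbb{T}^{d}$ and
$B$ over the balls of radius less than $1/2$.
\end{theorem}

Schmidt \cite{schmidt} found the exponent in the lower bound. The stated form comes
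from the Fourier analytic methods of Beck \cite{beck} and Montgomery
\cite{montgomery}. The upper bound is obtained by Beck's jittered sampling
\cite{beckupper}, which applies to every convex body. We refer to
\cite{BC,matousek} for the general theory.\medskip

The lower bound holds in quadratic mean, and this side of the problem is well
understood. Brandolini, Colzani and Travaglini \cite{BCT} have extended it to general
measures and to similar copies of sets with fractal boundary, and have shown that
their estimate is sharp in $L^{2}$ for the Lebesgue measure. For smooth convex bodies
no rotations are needed, see \cite{BT,BCT2}. The lower bound is also attained in
$L^{p}$ for $2\leq p<\infty$, see \cite{BCCGT}.

For the supremum, which is the quantity originally asked about, the factor
$\sqrt{\log N}$ has remained. The question of removing it, for balls in spheres and
projective spaces, is recorded as open in the recent paper \cite{BEGLM}. It has been
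removed for half-spaces: Matou\v{s}ek \cite{mathalf} matched the lower bound of
Alexander \cite{alexander}. But at the resolution $N^{-1/d}$ there are only about $N$
half-spaces, that is, as many constraints as points, and the partial coloring method
of \cite{mathalf} depends on this balance. The translated and dilated copies of a
smooth body impose about $N^{1+1/d}$ constraints.\medskip

In this paper we show that the logarithm can nevertheless be removed for a dense
family of smooth bodies with positive curvature. As far as we know, these are the
first curved bodies for which the exact order of this discrepancy is determined. For
the Euclidean ball we do not close the gap, but we halve the exponent of the
logarithm.

Our points are obtained by perturbing a grid twice. First we shear it by a slowly
varying random field. By stationary phase, each frequency of the grid contributes to
the discrepancy through a single boundary point of the body, and the shear gives
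essentially independent phases to different directions. The size of the resulting
sum is governed by an arithmetic property of the support function of the body, and no
longer by the number of its copies. Then we move each point at random by a small
fraction of the mesh. This damps the high frequencies, and costs much less than a
full jittering.

Several ingredients are classical. The Fourier analysis of lattice points in convex
bodies goes back to Kendall \cite{kendall} and Hlawka \cite{hlawka}, the estimate of
random trigonometric sums on a net to Salem and Zygmund \cite{SZ}, and the idea of
adapting a convex curve to the lattice to Jarn\'{\i}k \cite{jarnik}. Grids perturbed by
independent random displacements with a general law are studied, in quadratic mean, in
\cite{CT,BBT}.

\section{Notation and Main Results}

Throughout the paper $d\geq2$, $e(t)=e^{2\pi it}$, $|F|$ is the Lebesgue measure of
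$F$, and $\Sigma_{d-1}$ is the unit sphere. Let $\mathcal{K}$ be the family of the
convex bodies $\Omega\subset\mathbb{R}^{d}$ which contain the origin in their
interior and have $C^{\infty}$ boundary with everywhere positive Gaussian curvature.
The support function
\[
h(\xi)=\max_{y\in\Omega}\xi\cdot y
\]
is smooth for $\xi\neq0$, and $\nabla h(\xi)$ is the point of $\partial\Omega$ where
the outer normal has the direction of $\xi$. The support functions of the bodies in
$\mathcal{K}$ form an open subset of $C^{\infty}(\Sigma_{d-1})$, see
\cite[Section 2.5]{schneider}. We give $\mathcal{K}$ this topology.

For $\Omega\in\mathcal{K}$ and $\mathcal{P}_{N}=\{z_{1},\ldots,z_{N}\}\subset
\mathbb{T}^{d}$ we set
\[
\mathcal{D}_{N}(x,\tau)=\card\bigl((\mathcal{P}_{N}+\mathbb{Z}^{d})\cap
(x+\tau\Omega)\bigr)-N\tau^{d}|\Omega|
\]
and
\[
\Delta_{\Omega}(N)=\inf_{\mathcal{P}_{N}}\ \sup_{x\in\mathbb{T}^{d},\ 0<\tau\leq1}
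|\mathcal{D}_{N}(x,\tau)|.
\]
When $\Omega$ has diameter less than $1$ this is the usual discrepancy in the torus.
The letter $c$ denotes positive constants which may change at each occurrence. They
may depend on $d$, on $\Omega$ and on the exponent $\gamma$ introduced below, but not
on $N$ or on the parameters $M,J,j,l$ of the proofs.

\subsection{Discrepancy for smooth convex bodies}

Our main result is the following.

\begin{theorem}\label{main}
There is a dense subset $\mathcal{K}_{0}$ of $\mathcal{K}$ with the following
property. For every $\Omega\in\mathcal{K}_{0}$ there exist $c_{1},c_{2}>0$ such that,
for every $N\geq1$,
\[
c_{1}\,N^{1/2-1/(2d)}\leq\Delta_{\Omega}(N)\leq c_{2}\,N^{1/2-1/(2d)}.
\]
Moreover, every origin-symmetric body in $\mathcal{K}$ is a limit of
origin-symmetric bodies in $\mathcal{K}_{0}$.
\end{theorem}

In particular, there are norms arbitrarily $C^{\infty}$-close to the Euclidean one
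whose balls attain the lower bound of Theorem \ref{classical}. Hence that bound
cannot be improved by any argument which is stable under smooth perturbations of the
ball. No prescribed improvement can hold for a typical body either.

\begin{corollary}\label{baire}
Let $\omega(N)\rightarrow+\infty$. Then the bodies $\Omega$ such that
\[
\liminf_{N\rightarrow+\infty}\frac{\Delta_{\Omega}(N)}{\omega(N)\,N^{1/2-1/(2d)}}=0
\]
form a residual subset of $\mathcal{K}$.
\end{corollary}

\subsection{Discrepancy for Euclidean balls}

For the ball itself we obtain a power of the logarithm which does not depend on the
dimension.

\begin{theorem}\label{ball}
Let $B\subset\mathbb{R}^{d}$ be a Euclidean ball centered at the origin. Then, for
every $N\geq2$,
\[
\Delta_{B}(N)\leq c\,N^{1/2-1/(2d)}(\log N)^{1/4}.
\]
For an arbitrary $\Omega\in\mathcal{K}$ the same estimate holds with
$(\log N)^{1/2-1/(2d)}$ in place of $(\log N)^{1/4}$.
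\end{theorem}

\begin{remark}
The exponent $1/4$ is the one in Hardy's omega theorem for the circle problem
\cite{hardy}. We do not know whether it is optimal here, nor whether $B$ satisfies
the conclusion of Theorem \ref{main}. Our bound for the constant $c_{2}$ in that
theorem is not locally uniform in $\Omega$, so one cannot pass to the limit. We also
point out that Theorem \ref{main} does not allow rotations of the body, and that we
do not treat spherical caps.
\end{remark}

\subsection{An arithmetic criterion}

Both upper bounds come from a single statement. For $l=0,1,\ldots$ let
\[
\Lambda_{l}=\{k\in\mathbb{Z}^{d}:2^{l}\leq|k|<2^{l+1}\},\qquad
v_{l}(t)=\bigl(e(t\,h(k))\bigr)_{k\in\Lambda_{l}}\in\mathbb{C}^{\Lambda_{l}}.
\]
Consider the finite sets $V\subset\mathbb{C}^{\Lambda_{l}}$ whose elements have all
entries of modulus at most $2$, and whose convex hull contains $v_{l}(t)$ for every
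real $t$. Let $V_{l}$ be such a set of least cardinality, and put
\[
H_{l}=H_{l}(\Omega)=\log\card V_{l}.
\]
This number is small when the values $h(k)$ satisfy many rational relations. It does
not change if $\Omega$ is dilated.

\begin{theorem}\label{criterion}
Let $\Omega\in\mathcal{K}$ and assume that $H_{l}\leq c\,2^{\gamma l}$ for every
$l\geq0$.\newline
i) If $0<\gamma<1$, then $\Delta_{\Omega}(N)\leq c\,N^{1/2-1/(2d)}$ for every
$N\geq1$.\newline
ii) If $2\leq\gamma\leq d$, then
$\Delta_{\Omega}(N)\leq c\,N^{1/2-1/(2d)}(\log N)^{1/2-1/(2\gamma)}$ for every
$N\geq2$.
\end{theorem}

\subsection{Examples}

We estimate $H_{l}$ in three cases. The first two, together with Theorem
\ref{criterion} ii), prove Theorem \ref{ball}.

\begin{example}
The unit circle lies in the square with vertices $\pm1\pm i$. Hence for any body we
may take $V=\{\pm1\pm i\}^{\Lambda_{l}}$, and $H_{l}\leq c\,2^{dl}$.
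\end{example}

\begin{example}
For a ball centered at the origin $h(k)$ depends only on the integer $|k|^{2}$, which
takes fewer than $4^{l+1}$ values on $\Lambda_{l}$. We may take as $V$ the set of the
vectors with entries in $\{\pm1\pm i\}$ which depend only on $|k|^{2}$. Hence
$H_{l}\leq c\,2^{2l}$.
\end{example}

\begin{example}\label{rational}
Let $Q$ be a positive integer and assume that $Qh(k)\in\mathbb{Z}$ for every
$k\in\Lambda_{l}$. Then
\[
H_{l}\leq\log Q+c\,(l+1).
\]
Indeed $v_{l}$ has period $Q$, and its derivative has $\ell^{1}$ norm at most
$c\,2^{(d+1)l}$. So there is a set of at most $c\,Q\,2^{(d+1)l}$ numbers $t_{0}$ such
that every $t$ satisfies $\|v_{l}(t)-v_{l}(t_{0})\|_{\ell^{1}}\leq1/2$ for one of
them. Then $v_{l}(t)$ is a convex combination of the $4\card\Lambda_{l}$ vectors
obtained by adding $\pm1$ or $\pm i$ to one entry of $v_{l}(t_{0})$.
\end{example}

\section{Lower bounds}

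The lower bound in Theorem \ref{main} is known for every body in $\mathcal{K}$, see
\cite{BT,BCT2}. We include its short proof, since it rests on an expansion that we
need anyway. Let $\kappa(\xi)$ be the Gaussian curvature of $\partial\Omega$ at
$\nabla h(\xi)$, and let
\[
b(\xi)=\frac{e(-(d+1)/8)}{2\pi\sqrt{\kappa(\xi)}}\,|\xi|^{-(d+1)/2}.
\]

\begin{lemma}\label{phase}
There is an integer $m$ such that, for every smooth function $a$ and every
$\xi\neq0$,
\begin{align*}
\int_{\Omega}a(y)e(\xi\cdot y)\,dy
={}&b(\xi)\,e(h(\xi))\,a(\nabla h(\xi))
+\overline{b(-\xi)}\,e(-h(-\xi))\,a(\nabla h(-\xi))\\
&+O\bigl(\|a\|_{C^{m}(\Omega)}|\xi|^{-(d+3)/2}\bigr).
\end{align*}
\end{lemma}

\begin{proof}
For $|\xi|\leq1$ every term is dominated by the remainder, so let $|\xi|\geq1$. The
method of stationary phase \cite[Section 7.7]{hormander} gives, for a suitable
$m_{0}$ and every smooth $f$,
\begin{align*}
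\int_{\partial\Omega}f(y)e(\xi\cdot y)\,dS(y)
={}&|\xi|^{-(d-1)/2}\sum_{\pm}\frac{f(\nabla h(\pm\xi))}{\sqrt{\kappa(\pm\xi)}}\,
e\Bigl(\pm h(\pm\xi)\mp\frac{d-1}{8}\Bigr)\\
&+O\bigl(\|f\|_{C^{m_{0}}}|\xi|^{-(d+1)/2}\bigr).
\end{align*}
If $\Theta=\xi/|\xi|$ and $\nu$ is the outer unit normal, by the divergence theorem
\[
2\pi i|\xi|\int_{\Omega}a\,e(\xi\cdot y)\,dy
=\int_{\partial\Omega}(\Theta\cdot\nu)\,a\,e(\xi\cdot y)\,dS
-\int_{\Omega}(\Theta\cdot\nabla a)\,e(\xi\cdot y)\,dy.
\]
Apply this identity $d+1$ times. The first boundary integral produces the two main
terms. The other boundary integrals and the last volume integral are absorbed in the
remainder.
\end{proof}

\begin{theorem}\label{lower}
Let $\Omega\in\mathcal{K}$. Then for every $\mathcal{P}_{N}$
\[
\int_{1/2}^{1}\int_{\mathbb{T}^{d}}|\mathcal{D}_{N}(x,\tau)|^{2}\,dx\,d\tau
\geq c\,N^{1-1/d}.
\]
\end{theorem}

\begin{proof}
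For $k\neq0$ the $k$-th Fourier coefficient of $\mathcal{D}_{N}(\cdot,\tau)$ is the
product of $P(k)=\sum_{j}e(-k\cdot z_{j})$ and $\int_{\tau\Omega}e(k\cdot y)\,dy$.
Since $h(k)+h(-k)\geq c|k|$, the two main terms of Lemma \ref{phase} are
asymptotically orthogonal as functions of $\tau$. Hence there is $c_{0}$ such that
\[
\int_{1/2}^{1}\Bigl|\int_{\tau\Omega}e(k\cdot y)\,dy\Bigr|^{2}d\tau
\geq c\,|k|^{-d-1}\qquad\text{for }|k|>c_{0}.
\]
We now use the argument of Cassels and Montgomery \cite[Chapter 6]{montgomery}. The
Fej\'{e}r kernel $F_{X}$ of $\mathbb{T}^{d}$ is nonnegative, its coefficients lie in
$[0,1]$ and vanish for $|k|_{\infty}\geq X$, and $F_{X}(0)=X^{d}$. Thus
\[
\sum_{|k|_{\infty}<X}|P(k)|^{2}\geq\sum_{j,j'}F_{X}(z_{j}-z_{j'})\geq NX^{d}.
\]
The terms with $|k|\leq c_{0}$ contribute at most $c_{1}N^{2}$. If $X$ is the least
integer with $X^{d}\geq2c_{1}N$, Parseval's identity bounds the integral in the
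statement from below by $c\,X^{-d-1}NX^{d}\geq c\,N^{1-1/d}$.
\end{proof}

\section{Proof of Theorem \ref{criterion}}

Fix an even smooth probability density $\psi$ supported in the unit ball of
$\mathbb{R}^{d}$. Let $J\geq1$ be an integer. By a \emph{shear field of order $J$} we
mean a smooth map $w=(w_{1},\ldots,w_{d}):\mathbb{T}^{d}\rightarrow\mathbb{R}^{d}$
such that $w_{\alpha}(y)$ does not depend on $y_{\alpha}$, and
\begin{equation}\label{shear}
\|w\|_{C^{m}}\leq c_{m}2^{c_{m}J}\qquad(m=0,1,\ldots).
\end{equation}
The constants $c_{m}$ depend only on $m$, $d$ and $\Omega$, and are those produced in
Lemma \ref{field}. For $x,u\in\mathbb{T}^{d}$, $0<\tau\leq2$ and $t\in\mathbb{R}$, we
write
\[
y_{k}=x+\tau\nabla h(k)
\]
and we associate to $w$ the sum
\[
S(x,\tau,u,t)=\tau^{(d-1)/2}\sum_{k\in\mathbb{Z}^{d}\setminus\{0\}}
\widehat{\psi}(2^{-J}k)\,b(k)\,e\bigl(k\cdot u+t\,h(k)-k\cdot w(y_{k})\bigr).
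\]
Let $\|S\|_{\infty}$ be the supremum of $|S|$ in all four variables. The triangle
inequality gives
\begin{equation}\label{trivial}
\|S\|_{\infty}\leq c\,2^{J(d-1)/2}.
\end{equation}
The first lemma reduces the problem to an estimate for $S$.

\begin{lemma}\label{points}
Let $M$ be a sufficiently large integer, let $2\leq2^{J}\leq2\log M$, and let $w$ be
a shear field of order $J$. Then
\[
\Delta_{\Omega}(M^{d})\leq c\,M^{(d-1)/2}
\Bigl(\|S\|_{\infty}+\sqrt{2^{-J}\log M}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $N=M^{d}$. In this proof $\mathcal{L}$ stands for any quantity bounded by
$c\,(\log M)^{c}$.

1) \emph{The points.} Let $\mathbf{e}_{1},\ldots,\mathbf{e}_{d}$ be the canonical
basis and let
\[
T_{\alpha}(y)=y-M^{-1}w_{\alpha}(y)\,\mathbf{e}_{\alpha},\qquad
T=T_{d}\circ\cdots\circ T_{1}.
\]
Since $w_{\alpha}$ does not depend on $y_{\alpha}$, each $T_{\alpha}$ is a measure
preserving diffeomorphism of $\mathbb{R}^{d}$, and it commutes with the integer
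translations. We have $T(y)=y-M^{-1}\widetilde{w}(y)$, where
$\widetilde{w}_{\alpha}=w_{\alpha}\circ T_{\alpha-1}\circ\cdots\circ T_{1}$. By
(\ref{shear}), for each fixed $m$,
\begin{equation}\label{tilde}
\|\widetilde{w}\|_{C^{m}}\leq\mathcal{L},\qquad
\|\widetilde{w}-w\|_{\infty}\leq M^{-1}\mathcal{L}.
\end{equation}
For $M$ large, both $T$ and $T^{-1}$ have Lipschitz constant at most $2$.

Let $\eta_{n}$, $n\in(\mathbb{Z}/M\mathbb{Z})^{d}$, be independent random vectors with
density $\psi$, and define
\[
z_{n}=T^{-1}\bigl(M^{-1}(n+2^{-J}\eta_{n})\bigr),\qquad n\in\mathbb{Z}^{d}.
\]
This is a $\mathbb{Z}^{d}$-periodic set, which gives $N$ points in $\mathbb{T}^{d}$.

2) \emph{The expected discrepancy.} By the Poisson summation formula, and because $T$
preserves the measure, the expected number of the $z_{n}$ in a bounded Borel set is
the integral over that set of
\[
M^{d}\sum_{k\in\mathbb{Z}^{d}}\widehat{\psi}(2^{-J}k)\,e(Mk\cdot T(y)).
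\]
The term $k=0$ gives exactly $N$ times the measure of the set. Therefore
\[
\mathbb{E}\mathcal{D}_{N}(x,\tau)=(M\tau)^{d}\sum_{k\neq0}
\widehat{\psi}(2^{-J}k)\,e(Mk\cdot x)\int_{\Omega}a_{k}(y)\,e(M\tau k\cdot y)\,dy,
\]
where $a_{k}(y)=e(-k\cdot\widetilde{w}(x+\tau y))$. Let $M^{-1}\leq\tau\leq2$, and
apply Lemma \ref{phase} with $\xi=M\tau k$. Since
$\|a_{k}\|_{C^{m}}\leq|k|^{m}\mathcal{L}$ and $\widehat{\psi}$ decays rapidly, the
remainders add up to at most
\[
(M\tau)^{(d-3)/2}\mathcal{L}\leq M^{(d-2)/2}\mathcal{L}.
\]
The second main term for $k$ is the conjugate of the first main term for $-k$. By
(\ref{tilde}), replacing $\widetilde{w}$ with $w$ in these terms costs at most
$M^{(d-3)/2}\mathcal{L}$. We obtain
\begin{equation}\label{mean}
\mathbb{E}\mathcal{D}_{N}(x,\tau)=2M^{(d-1)/2}\operatorname{Re}S(x,\tau,Mx,M\tau)
+O\bigl(M^{(d-2)/2}\mathcal{L}\bigr).
\end{equation}

3) \emph{The fluctuations.} Let $\Omega$ contain the closed ball of radius $r_{0}$
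centered at the origin, and put
\[
\delta=\frac{4}{r_{0}2^{J}M},\qquad c_{0}=1+\frac{4}{r_{0}}.
\]
Fix $x$ and $c_{0}/M\leq\tau\leq3/2$. The set $Z_{n}$ of the possible positions of
$z_{n}$ has diameter at most $r_{0}\delta$. If $Z_{n}$ meets both $x+\tau\Omega$ and
its complement, then by convexity it is contained in the shell
\[
\bigl(x+(\tau+\delta)\Omega\bigr)\setminus\bigl(x+(\tau-\delta)\Omega\bigr).
\]
The number of these indices $n$ is thus at most the expected number of points in the
shell. By (\ref{mean}) and (\ref{trivial}), this is at most
\[
c\,N\delta+M^{(d-1)/2}\mathcal{L}\leq c\,2^{-J}M^{d-1}.
\]
Grouping the indices modulo $M$, we write the number of points in $x+\tau\Omega$ as a
sum of $N$ independent random variables. They are bounded by a constant, and all but
$c\,2^{-J}M^{d-1}$ of them are constant. By Hoeffding's inequality
\cite[Theorem 2.8]{BLM},
\[
\mathbb{P}\Bigl(|\mathcal{D}_{N}(x,\tau)-\mathbb{E}\mathcal{D}_{N}(x,\tau)|
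>s\sqrt{2^{-J}M^{d-1}}\Bigr)\leq2\exp(-c\,s^{2}).
\]
There are at most $2N^{d+1}$ pairs $(x,\tau)\in[0,1)^{d}\times[c_{0}/M,3/2]$ with
coordinates in $N^{-1}\mathbb{Z}$. Taking for $s$ a large multiple of
$\sqrt{\log M}$, we find a choice of the $\eta_{n}$ such that at all these pairs
\begin{equation}\label{grid}
|\mathcal{D}_{N}(x,\tau)|\leq c\,M^{(d-1)/2}
\Bigl(\|S\|_{\infty}+\sqrt{2^{-J}\log M}\Bigr).
\end{equation}
Here we have absorbed the remainder in (\ref{mean}), using $2^{-J}\log M\geq1/2$.

If $2c_{0}/M\leq\tau\leq1$ and $x$ is arbitrary, the body $x+\tau\Omega$ lies between
two of the copies just considered, with volumes that differ by at most $c/N$. Hence
(\ref{grid}) holds for it too. If $\tau<2c_{0}/M$, then both $N\tau^{d}$ and the
number of points in $x+\tau\Omega$ are bounded.
\end{proof}

It remains to choose $w$. A vector in $\mathbb{Z}^{d}\setminus\{0\}$ is primitive if
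its coordinates are coprime. Two distinct primitive vectors are either opposite, or
span a parallelogram of area at least $1$. In both cases
\begin{equation}\label{directions}
\Bigl|\frac{k}{|k|}-\frac{k'}{|k'|}\Bigr|\geq\frac{1}{|k|\,|k'|}.
\end{equation}
The next lemma will ensure that a shear in a thin tube affects few directions.

\begin{lemma}\label{tubes}
There exists $c_{\ast}>0$ with the following property. For every $K\geq1$ and every
line in $\mathbb{R}^{d}$, there are at most two primitive vectors $k$ with
$|k|\leq K$ such that $\nabla h(k)$ lies within distance $c_{\ast}K^{-4}$ of the
line.
\end{lemma}

\begin{proof}
Suppose that three such points $p_{1},p_{2},p_{3}$ lie within distance $\varepsilon$
of the line, and that their projections on it are in this order. Then
$|p_{2}-sp_{1}-(1-s)p_{3}|\leq2\varepsilon$ for some $0\leq s\leq1$. The Gauss map is
Lipschitz, so by (\ref{directions}) the three points are at mutual distances at least
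$cK^{-2}$. Since the curvature is positive,
$(p-p')\cdot\nu(p)\geq c|p-p'|^{2}$ for all $p,p'\in\partial\Omega$. Hence
\[
2\varepsilon\geq s\,(p_{2}-p_{1})\cdot\nu(p_{2})
+(1-s)(p_{2}-p_{3})\cdot\nu(p_{2})\geq cK^{-4}.\qedhere
\]
\end{proof}

Put $\lambda_{j}=j+1$ if $d=2$, and $\lambda_{j}=1$ if $d\geq3$. The following lemma
is the main step of the proof.

\begin{lemma}\label{field}
Let $0<\gamma\leq d$ and assume that $H_{l}\leq c\,2^{\gamma l}$ for every $l$. Then
for every $J\geq1$ there is a shear field of order $J$ such that
\[
\|S\|_{\infty}\leq c\sum_{j=1}^{J}\lambda_{j}^{1/2}\,2^{j(\gamma-1)/2}.
\]
\end{lemma}

\begin{proof}
1) \emph{The form of the field.} Fix an integer $A\geq10$ such that
$\sqrt{d}\,2^{10-A}\leq c_{\ast}$. Fix also a smooth real function $\beta$ on
$\mathbb{R}^{d-1}$, supported in $(-1,1)^{d-1}$, with
\[
\sum_{p\in\mathbb{Z}^{d-1}}\beta(\,\cdot-p)^{2}=1.
\]
Write $y^{(\alpha)}$ for the vector $y$ with the coordinate $y_{\alpha}$ deleted. We
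look for $w=w^{(1)}+\cdots+w^{(J)}$, where
\[
w_{\alpha}^{(j)}(y)=2^{-j}\sum_{p\in\mathbb{Z}^{d-1}}g_{\alpha,p}^{(j)}\,
\beta\bigl(2^{Aj}y^{(\alpha)}-p\bigr).
\]
The coefficients depend only on the class of $p$ modulo $2^{Aj}$, and they will
satisfy
\begin{equation}\label{coeff}
|g_{\alpha,p}^{(j)}|\leq c_{0}\,j,
\end{equation}
with $c_{0}$ depending only on $d$ and $A$. Let $W_{0}=0$ and
$W_{j}=w^{(1)}+\cdots+w^{(j)}$. By (\ref{coeff}),
\begin{equation}\label{Wj}
\|W_{j}\|_{C^{m}}\leq c_{m}2^{Amj},
\end{equation}
so that $w=W_{J}$ is a shear field of order $J$.

For $0\leq j\leq J$ let
\[
\varphi_{j}(k)=\widehat{\psi}(2^{-J}k)\exp\Bigl(-2\pi^{2}|k|^{2}
\sum_{j<r\leq J}4^{-r}\Bigr),
\]
\[
S_{j}(x,\tau,u,t)=\tau^{(d-1)/2}\sum_{k\neq0}\varphi_{j}(k)\,b(k)\,
e\bigl(k\cdot u+t\,h(k)-k\cdot W_{j}(y_{k})\bigr).
\]
Using the Gaussian factor when $j<J$, and the decay of $\widehat{\psi}$ when $j=J$,
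we get
\begin{equation}\label{decay}
|\varphi_{j}(k)|\leq c\,(1+2^{-j}|k|)^{-d-1}.
\end{equation}
Thus $\|S_{0}\|_{\infty}\leq c$, while $S_{J}=S$. It is enough to show that, once
$w^{(1)},\ldots,w^{(j-1)}$ have been chosen subject to (\ref{coeff}), we can choose
$w^{(j)}$, also subject to (\ref{coeff}), so that
\begin{equation}\label{step}
\|S_{j}-S_{j-1}\|_{\infty}\leq c\,\lambda_{j}^{1/2}\,2^{j(\gamma-1)/2}.
\end{equation}

2) \emph{The random choice.} Let the $d\,2^{A(d-1)j}$ coefficients
$g_{\alpha,p}=g_{\alpha,p}^{(j)}$ be independent standard Gaussian variables. If
$c_{0}$ is large, (\ref{coeff}) holds with probability at least $3/4$. For every $y$
the variable $k\cdot w^{(j)}(y)$ is a centered Gaussian with variance
$4^{-j}|k|^{2}$. Hence
\[
\varphi_{j}(k)\,\mathbb{E}\,e\bigl(-k\cdot w^{(j)}(y)\bigr)=\varphi_{j-1}(k),
\]
and $\mathbb{E}S_{j}=S_{j-1}$. For $v\in\mathbb{C}^{\Lambda_{l}}$ define
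\[
F_{l,v}(x,\tau,u)=\tau^{(d-1)/2}\sum_{k\in\Lambda_{l}}\varphi_{j}(k)\,b(k)\,v_{k}\,
e\bigl(k\cdot u-k\cdot W_{j}(y_{k})\bigr)
\]
and $G_{l,v}=F_{l,v}-\mathbb{E}F_{l,v}$. Then
$S_{j}-S_{j-1}=\sum_{l}G_{l,v_{l}(t)}$. Since $G_{l,v}$ is linear in $v$, for every
$t$ we have
\begin{equation}\label{convex}
|S_{j}-S_{j-1}|\leq\sum_{l\geq0}\max_{v\in V_{l}}|G_{l,v}(x,\tau,u)|.
\end{equation}
In this way the variable $t$ has been eliminated.

By (\ref{decay}), for $v\in V_{l}$ and any value of the coefficients,
\[
|G_{l,v}|\leq c\,\tau^{(d-1)/2}\,2^{l(d-1)/2}\,(1+2^{l-j})^{-d-1}.
\]
So the terms with $l\geq2j$ contribute at most $c\,4^{-j}$ to (\ref{convex}).
Moreover, if $\tau\leq4^{-j}$, the whole sum is at most
$c\,2^{-j(d-1)/2}\leq c\,2^{-j/2}$. Both bounds are admissible in (\ref{step}). From
now on
\[
0\leq l<2j,\qquad4^{-j}\leq\tau\leq2.
\]

3) \emph{Concentration.} Fix $x,\tau,u,l$ and $v\in V_{l}$, and regard $F_{l,v}$ as a
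function of the Gaussian coefficients. Say that $k$ is \emph{linked} to
$g_{\alpha,p}$ if
\[
\beta\bigl(2^{Aj}y_{k}^{(\alpha)}-p'\bigr)\neq0\qquad
\text{for some }p'\equiv p\pmod{2^{Aj}}.
\]
This depends only on the direction of $k$. Each $k$ is linked to at most $d\,2^{d-1}$
coefficients.

Conversely, the points $y_{k}$ with $k$ linked to a given $g_{\alpha,p}$ lie in tubes
of radius $\sqrt{d}\,2^{-Aj}$, parallel to $\mathbf{e}_{\alpha}$, which are integer
translates of one another. A bounded number of these tubes meet $x+\tau\Omega$. The
map $y\mapsto(y-x)/\tau$ sends $y_{k}$ to $\nabla h(k)$, and sends each tube to a
tube of radius at most
\[
\sqrt{d}\,2^{(2-A)j}\leq c_{\ast}(4^{j})^{-4}.
\]
By Lemma \ref{tubes}, each coefficient is therefore linked to a bounded number of
primitive vectors of length at most $4^{j}$. Observe that $2^{l+1}\leq4^{j}$.

Let $n_{\alpha,p}$ be the number of the $k\in\Lambda_{l}$ linked to $g_{\alpha,p}$. A
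primitive vector $k_{0}$ has at most $2^{l+1}/|k_{0}|$ positive multiples in
$\Lambda_{l}$. By the two bounds on the links and the Cauchy--Schwarz inequality,
\[
\sum_{\alpha,p}n_{\alpha,p}^{2}\leq c\sum_{0<|k_{0}|<2^{l+1}}
\frac{4^{l+1}}{|k_{0}|^{2}}\leq c\,\lambda_{l}\,2^{dl},
\]
where $p$ runs over the classes modulo $2^{Aj}$. Differentiating and using
(\ref{decay}), we obtain
\[
\Bigl|\frac{\partial F_{l,v}}{\partial g_{\alpha,p}}\Bigr|
\leq c\,\varepsilon_{l}\,2^{-l(d+1)/2}\,n_{\alpha,p},\qquad
\varepsilon_{l}=\min\{2^{l-j},2^{-d(l-j)}\}.
\]
Hence $F_{l,v}$ is a Lipschitz function of the coefficients, for the Euclidean norm,
with constant
\[
\sigma_{l}=c\,\varepsilon_{l}\,\lambda_{l}^{1/2}\,2^{-l/2}.
\]
A real $\sigma$-Lipschitz function of a standard Gaussian vector deviates from its
mean by more than $s\sigma$ with probability at most $2\exp(-s^{2}/2)$, see
\cite[Theorem 5.6]{BLM}. We apply this to the real and imaginary parts, and get
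\begin{equation}\label{gauss}
\mathbb{P}\bigl(|G_{l,v}(x,\tau,u)|>s\,\sigma_{l}\bigr)\leq4\exp(-s^{2}/4).
\end{equation}

4) \emph{Uniformity.} When (\ref{coeff}) holds, (\ref{Wj}) shows that the gradient of
$G_{l,v}$ in the variables
$(x,\tau,u)\in\mathbb{T}^{d}\times[4^{-j},2]\times\mathbb{T}^{d}$ is at most
$2^{cj}$. We can therefore fix a net of at most $2^{cj}$ points in this set such
that, whenever (\ref{coeff}) holds, the supremum of each $|G_{l,v}|$ exceeds its
maximum on the net by at most $4^{-j}$. The size of this net does not depend on $J$.

Apply (\ref{gauss}), with $s$ a large multiple of $(H_{l}+j)^{1/2}$, to every point
of the net, every $l<2j$, and each of the $\exp(H_{l})$ vectors in $V_{l}$. With
probability at least $3/4$ none of the exceptional events occurs. So there is a
choice of the coefficients which satisfies (\ref{coeff}) and for which, by
(\ref{convex}),
\[
\|S_{j}-S_{j-1}\|_{\infty}\leq c\,2^{-j/2}
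+c\,\lambda_{j}^{1/2}\sum_{l<2j}\varepsilon_{l}\,2^{-l/2}(H_{l}+j)^{1/2}.
\]
For $l\leq j$ we have $H_{l}+j\leq c\,2^{\gamma j}$, and for $l>j$ we have
$H_{l}+j\leq c\,2^{\gamma l}$. Since $\gamma\leq d$, the last sum is at most
\[
c\,2^{\gamma j/2}\sum_{l\leq j}2^{l/2-j}
+c\sum_{l>j}2^{-d(l-j)}\,2^{l(\gamma-1)/2}\leq c\,2^{j(\gamma-1)/2}.
\]
This proves (\ref{step}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Assume first that $N=M^{d}$, with $M$ large.

i) Choose $J$ with $\log M\leq2^{J}<2\log M$. Since $\gamma<1$, Lemma \ref{field}
gives a shear field with $\|S\|_{\infty}\leq c$. By Lemma \ref{points},
$\Delta_{\Omega}(M^{d})\leq c\,M^{(d-1)/2}$.

ii) Choose $J$ with $(\log M)^{1/\gamma}\leq2^{J}<2(\log M)^{1/\gamma}$. There is a
shear field with $\|S\|_{\infty}\leq c\,2^{J(\gamma-1)/2}$. For $d\geq3$ this is Lemma
\ref{field}. For $d=2$ we have $\gamma=2$, and it is enough to take $w=0$ and use
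(\ref{trivial}). By Lemma \ref{points},
\[
\Delta_{\Omega}(M^{d})\leq c\,M^{(d-1)/2}(\log M)^{1/2-1/(2\gamma)}.
\]

For a general $N$ let $M=\lfloor N^{1/d}\rfloor$ and $N'=N-M^{d}$. If $N$ is large,
then $N'\leq N/2$. The union of two point sets, which we may make disjoint by a
translation, shows that
\[
\Delta_{\Omega}(N)\leq\Delta_{\Omega}(M^{d})+\Delta_{\Omega}(N').
\]
We iterate until a bounded number of points is left. These contribute a bounded
discrepancy, and the other terms are dominated by a geometric series.
\end{proof}

\section{Proof of Theorem \ref{main}}

We define
\[
\mathcal{K}_{0}=\Bigl\{\Omega\in\mathcal{K}:\ \sup_{l\geq0}\,2^{-l/2}H_{l}(\Omega)
<+\infty\Bigr\}.
\]
The density of this set is a consequence of the following lemma, in which we round
the values of a support function at all the integer points without losing smoothness.

\begin{lemma}\label{dyadic}
Let $h$ be the support function of a body in $\mathcal{K}$. For every integer
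$q\geq1$ there is a function $h^{\ast}$, smooth outside the origin and positively
homogeneous of degree one, such that
\[
2^{q+l^{2}}h^{\ast}(k)\in\mathbb{Z}\qquad\text{for every }l\geq0
\text{ and }k\in\Lambda_{l},
\]
and $\|h^{\ast}-h\|_{C^{m}(\Sigma_{d-1})}\leq c_{m}2^{-q}$ for every $m$, with $c_{m}$
independent of $q$. If $h$ is even, so is $h^{\ast}$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a smooth radial function supported in the unit ball, with
$\zeta(0)=1$. We start from $h_{-1}=h$. Given $h_{l-1}$, for each primitive
$k\in\Lambda_{l}$ let $\theta_{k}$ be the unique number such that
\[
0\leq\theta_{k}<2^{-q-l^{2}},\qquad h_{l-1}(k)+\theta_{k}\in2^{-q-l^{2}}\mathbb{Z}.
\]
Then define
\[
h_{l}(\xi)=h_{l-1}(\xi)+|\xi|\sum_{\substack{k\in\Lambda_{l}\\k\text{ primitive}}}
\frac{\theta_{k}}{|k|}\,
\zeta\Bigl(4^{l+2}\Bigl(\frac{\xi}{|\xi|}-\frac{k}{|k|}\Bigr)\Bigr).
\]
By (\ref{directions}), the directions of the primitive vectors of length less than
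$2^{l+1}$ are at mutual distances at least $4^{-l-1}$. So the terms of the sum have
disjoint supports on $\Sigma_{d-1}$. Moreover $h_{l}(k)=h_{l-1}(k)+\theta_{k}$ for the
primitive $k\in\Lambda_{l}$, and $h_{l}(k)=h_{l-1}(k)$ for the primitive $k$ with
$|k|<2^{l}$. We also have
\[
\|h_{l}-h_{l-1}\|_{C^{m}(\Sigma_{d-1})}\leq c_{m}\,2^{-q-l^{2}}4^{ml},
\]
which is summable in $l$ for every $m$. Hence $h_{l}$ converges in
$C^{\infty}(\Sigma_{d-1})$ to a function $h^{\ast}$ that satisfies the required
estimates.

Every $k\in\Lambda_{l}$ is a positive integer multiple of a primitive
$k_{0}\in\Lambda_{l'}$ with $l'\leq l$. Thus $h^{\ast}(k)$ is an integer multiple of
$h^{\ast}(k_{0})=h_{l'}(k_{0})\in2^{-q-l^{2}}\mathbb{Z}$. Finally, if $h_{l-1}$ is
even, then $\theta_{-k}=\theta_{k}$ and $h_{l}$ is even.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Omega\in\mathcal{K}$. For $q$ large, the function $h^{\ast}$ of Lemma
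\ref{dyadic} is the support function of a body $\Omega^{\ast}\in\mathcal{K}$, which
tends to $\Omega$ as $q\rightarrow+\infty$. It is origin-symmetric if $\Omega$ is. By
Example \ref{rational},
\[
H_{l}(\Omega^{\ast})\leq(q+l^{2})\log2+c\,(l+1),
\]
so that $\Omega^{\ast}\in\mathcal{K}_{0}$. This proves both density statements. For
the bodies in $\mathcal{K}_{0}$, the upper bound is Theorem \ref{criterion} i) with
$\gamma=1/2$, and the lower bound follows from Theorem \ref{lower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{baire}]
For $n\geq1$ let $U_{n}$ be the interior of the set of the bodies $\Omega'$ such that
\[
\Delta_{\Omega'}(N)\leq n^{-1}\omega(N)\,N^{1/2-1/(2d)}\qquad\text{for some }N\geq n.
\]
Let $\Omega\in\mathcal{K}_{0}$, so that also $2\Omega\in\mathcal{K}_{0}$. If $N\geq2$
and
\[
(1-N^{-1})\Omega\subseteq\Omega'\subseteq(1+N^{-1})\Omega,
\]
then every $x+\tau\Omega'$ with $\tau\leq1$ lies between two copies of $2\Omega$, with
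dilation factors at most $1$, whose volumes differ by at most $c/N$. Hence
\[
\Delta_{\Omega'}(N)\leq\Delta_{2\Omega}(N)+c\leq c\,N^{1/2-1/(2d)},
\]
with $c$ depending only on $d$ and $\Omega$. For each fixed $N$ these bodies $\Omega'$
form a neighborhood of $\Omega$. Taking $N$ large, we see that $\Omega\in U_{n}$. So
every $U_{n}$ is open and dense, and the bodies in $\bigcap_{n}U_{n}$ have the
required property.
\end{proof}

\end{document}
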